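\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ts}{\widetilde{\sigma}_{*}}
\allowdisplaybreaks

\begin{document}

\title{The spectral norm of Gaussian matrices with small weak variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every centered $d\times d$ Gaussian matrix $X$, with arbitrary correlations, satisfies $\E\|X\|\lesssim\epsilon^{-1}\sigma(X)+d^{\epsilon}\sigma_{*}(X)$ for all $0<\epsilon\leq1$, where $\sigma^{2}$ is the matrix variance and $\sigma_{*}^{2}$ is the weak variance. So the logarithm in the noncommutative Khintchine inequality disappears as soon as the weak variance is polynomially smaller than the matrix variance. No factor $d^{o(1)}$ can replace $d^{\epsilon}$. For Gaussian series with nonnegative, positive semidefinite or rank one coefficients we prove a finer bound, whose leading constant is optimal.
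\end{abstract}

\maketitle

\section{Introduction}
Consider a centered $d\times d$ random matrix with jointly Gaussian entries, $d\geq2$. It can be written as $X=\sum_{a=1}^{n}g_{a}A_{a}$, with i.i.d.~real standard Gaussians $g_{a}$ and $A_{a}\in M_{d}(\C)$. Two basic lower bounds for $\E\|X\|$, up to constants, are
\begin{align*}
\sigma(X)&=\max\big(\|\E(X^{*}X)\|,\|\E(XX^{*})\|\big)^{\frac12},\\
\sigma_{*}(X)&=\max_{\|u\|_{2}=\|w\|_{2}=1}\big(\E|\langle w,Xu\rangle|^{2}\big)^{\frac12}=\max_{x\in\C^{n},\,\|x\|_{2}=1}\Big\|\sum_{a=1}^{n}x_{a}A_{a}\Big\|.
\end{align*}
Their squares are the matrix variance and the weak variance, and $\sigma_{*}\leq\sigma$. The noncommutative Khintchine inequality \cite{LPP,Buchholz} states that
\begin{equation}\label{nck}
\sigma(X)\lesssim\E\|X\|\lesssim\sqrt{\log d}\;\sigma(X).
\end{equation}

The weak variance was long expected to decide whether the logarithm is present. The precise conjecture, see \cite{Tropp,vH,BB}, was
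\begin{equation}\label{oldconj}
\E\|X\|\lesssim\sigma(X)+\sqrt{\log d}\;\sigma_{*}(X).
\end{equation}
This holds for independent entries \cite{BvH}. For correlated entries, Bandeira and Boedihardjo \cite{BB}, building on Tropp \cite{Tropp}, proved
\begin{equation}\label{bb}
\E\|X\|\lesssim_{\epsilon}\sigma(X)+d^{\epsilon}v(X),
\end{equation}
where $v(X)^{2}$ is the norm of the covariance matrix of the entries. They noted two gaps between \eqref{bb} and \eqref{oldconj}: the factor $d^{\epsilon}$, and the parameter $v$, which can be far larger than $\sigma_{*}$.

Bandeira, Boedihardjo and van Handel \cite{BBvH} lowered $d^{\epsilon}$ to $(\log d)^{3/2}$. They also showed that \eqref{oldconj} is false, so the two gaps cannot be closed together. The first has now been closed by Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{Fock}. For self-adjoint $X$ they prove $\E\|X\|\leq2\sigma+6\kappa\sqrt{\log d}$, where $\kappa^{2}$ is the top eigenvalue of the block matrix $[A_{b}A_{a}]_{a,b}$; one has $\sigma_{*}\leq\kappa\leq v$. To our knowledge, no general improvement of \eqref{nck} under a hypothesis on $\sigma_{*}$ alone was known, apart from the net bound $\E\|X\|\lesssim\sqrt{d}\,\sigma_{*}$.

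Our main theorem closes the second gap.

\begin{theorem}\label{main1}
For every centered $d\times d$ Gaussian matrix $X$ and every $0<\epsilon\leq1$,
\[\E\|X\|\lesssim\frac{1}{\epsilon}\,\sigma(X)+d^{\epsilon}\sigma_{*}(X).\]
\end{theorem}

In particular, $\E\|X\|\sim_{\epsilon}\sigma(X)$ whenever $\sigma_{*}(X)\leq d^{-\epsilon}\sigma(X)$. The dependence on $d$ is optimal: no bound $\E\|X\|\lesssim\sigma+d^{o(1)}\sigma_{*}$ holds (Section \ref{sec:sums}). The theorem covers matrices that are far from the free models of \cite{BBvH}, including ones for which the bounds in terms of $v$ or $\kappa$ are no better than \eqref{nck}.

For many series a sharper inequality is available. Put
\[\ts(X)=\sup_{\|U\|_{F},\|V\|_{F}\leq1}\Big(\sum_{a=1}^{n}\|UA_{a}V\|_{1}^{2}\Big)^{\frac12},\]
where $\|\cdot\|_{1}$ is the trace norm and $U,V$ have any compatible sizes. This quantity depends on the chosen coefficients $A_{a}$, and $\sigma_{*}\leq\ts\leq\sigma$.

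\begin{theorem}\label{main2}
Let $X=\sum_{a}g_{a}A_{a}\neq0$ and $\Lambda=\log\big(e\,\sigma(X)^{2}/\ts(X)^{2}\big)$. Then, with a universal constant $C$,
\[\E\|X\|\leq\Big(2+C\,\frac{\log(e\Lambda)}{\Lambda}\Big)\,\sigma(X)\sqrt{\frac{\log(2d)}{\Lambda}}.\]
Moreover $\ts(X)=\sigma_{*}(X)$ in each of the following cases:
\begin{enumerate}[(1)]
\item all entries of all the $A_{a}$ are nonnegative;
\item all the $A_{a}$ are positive semidefinite;
\item all the $A_{a}$ have rank one.
\end{enumerate}
\end{theorem}

The constant $2$ cannot be lowered (Section \ref{sec:sums}). For general coefficients, $\ts$ cannot be replaced by $\sigma_{*}$ in this inequality, whatever the constant (Section \ref{sec:fermi}).

\begin{remark}
Theorem \ref{main1} is proved by the moment method. We cut a term of Wick's formula into $J$ intervals, at a cost of $d^{J}$. We then gain a power of $\sigma_{*}/\sigma$ for every two intervals that are joined by the pairing. The gain comes from a multiplicativity property of injective norms, Lemma \ref{mult}. Multiplicativity after pairing a tensor with its conjugate is the subject of the recent preprint \cite{Conj}, and the underlying problem goes back to \cite{Montanaro}. We claim no novelty for that lemma, but prove it in full in the form we need. The pairings that yield no gain at any scale are counted by a dyadic argument of the kind introduced by Klazar \cite{Klazar}. Theorem \ref{main2} has a separate proof, based on entropy.
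\end{remark}

\subsection{A conjecture on the dependence on $\epsilon$}
We have not determined the best coefficient of $\sigma(X)$ in Theorem \ref{main1}. Diagonal matrices with i.i.d.~entries and $d^{\epsilon}\sim(\log d)^{1/4}$ show that it is at least of order $\sqrt{\epsilon^{-1}\log(2/\epsilon)}$. We expect this to be the truth.

\begin{conjecture}
For every centered Gaussian matrix $X$ and $0<\epsilon\leq1$,
\[\E\|X\|\lesssim\sqrt{\epsilon^{-1}\log(2/\epsilon)}\;\sigma(X)+d^{\epsilon}\sigma_{*}(X).\]
\end{conjecture}

\subsection*{Notation}
We write $\|\cdot\|$ and $\|\cdot\|_{F}$ for the spectral and Frobenius norms, $|Z|=(Z^{*}Z)^{1/2}$ and $[n]=\{1,\ldots,n\}$. Inner products are linear in the second argument. The symbols $\lesssim$ and $\sim$ hide universal constants, unless a subscript is shown. The vectors in the definition of $\sigma_{*}$ are complex. For real $X$, restricting them to be real changes $\sigma_{*}$ by a factor of at most $2$.

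\section{Examples and applications}
\subsection{Tensor sums}\label{sec:sums}
Let $G_{1},\ldots,G_{m}$ be independent real symmetric $N\times N$ Gaussian matrices. Their entries on and above the diagonal are independent, with variance $2$ on the diagonal and $1$ off it. Put
\[X=\sum_{j=1}^{m}I^{\otimes(j-1)}\otimes G_{j}\otimes I^{\otimes(m-j)},\qquad d=N^{m}.\]
This is the construction used in \cite[Section 8.1]{BBvH} to disprove \eqref{oldconj}. Here $\sigma(X)^{2}=m(N+1)$. Also $\sigma_{*}(X)^{2}=2m$, because $\sigma_{*}(G_{j})^{2}=2$, and $\sigma_{*}^{2}$ is unchanged by tensoring with $I$ and subadditive over independent summands; equality is attained at a product vector. As $N\to\infty$,
\[\E\|X\|\geq m\,\E\lambda_{\max}(G_{1})=(2-o(1))\sqrt{m}\;\sigma(X).\]

Fix $m$ and let $N\to\infty$. Then $d^{o(1)}\sigma_{*}=o(\sigma)$, and $m$ can be arbitrarily large, so no bound $\E\|X\|\lesssim\sigma+d^{o(1)}\sigma_{*}$ holds. The coefficients are nonnegative and $\log(2d)/\Lambda\to m$, so Theorem \ref{main2} is asymptotically an equality for every $m$.

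For $m\geq2$, both $v$ and $\kappa$ are at least of order $\sigma$. Indeed, testing $[A_{b}A_{a}]_{a,b}$ on the vectors $(A_{a}e_{i})_{a}$ and averaging over $i$ gives
\[\kappa^{2}\sigma^{2}\geq\frac{1}{d}\sum_{a,b}\Tr(A_{a}A_{b}A_{a}A_{b})\geq\Big(1-\frac1m\Big)\sigma^{4}.\]

\subsection{Subspaces of matrices}
It is shown in \cite{BB} that a standard Gaussian on a subspace of dimension at least $d^{1+\epsilon}$ needs no logarithm. Dimension can be traded for stable rank, down to subspaces of dimension $d^{\epsilon}$.

\begin{corollary}
Let $\mathcal{M}\subset M_{d}(\R)$ be a subspace in which every matrix satisfies $\|A\|_{F}^{2}\geq r\|A\|^{2}$, and let $X$ be a standard Gaussian on $\mathcal{M}$. If $r\dim\mathcal{M}\geq d^{1+\epsilon}$ with $0<\epsilon\leq1$, then $\sigma(X)\lesssim\E\|X\|\lesssim\sigma(X)/\epsilon$.
\end{corollary}
\begin{proof}
We have $\sigma_{*}^{2}\leq4/r$ and $\sigma^{2}\geq d^{-1}\E\|X\|_{F}^{2}=d^{-1}\dim\mathcal{M}$. Hence $d^{\epsilon/2}\sigma_{*}\leq2\sigma$, and Theorem \ref{main1} applies with $\epsilon/2$.
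\end{proof}

There is also a deterministic consequence. If the spectral norm is Euclidean on a subspace of polynomial dimension, then a single row or column accounts for it, up to a constant.

\begin{corollary}
Let $A_{1},\ldots,A_{n}\in M_{d}(\R)$ satisfy $\|x\|_{2}\leq\|\sum_{a}x_{a}A_{a}\|\leq D\|x\|_{2}$ for all $x\in\R^{n}$. If $n\geq d^{\epsilon}$ with $0<\epsilon\leq1$, and $d$ is large enough in terms of $D$ and $\epsilon$, then there is a unit vector $u$ with
\[\sum_{a}\big(\|A_{a}u\|_{2}^{2}+\|A_{a}^{*}u\|_{2}^{2}\big)\gtrsim\epsilon^{2}n.\]
\end{corollary}
\begin{proof}
Here $\E\|X\|\gtrsim\sqrt{n}$ and $\sigma_{*}\leq2D$. Theorem \ref{main1} with $\epsilon/4$ gives $\sqrt{n}\lesssim\sigma/\epsilon+Dn^{1/4}$.
\end{proof}

\subsection{Kikuchi matrices}
These matrices were introduced for tensor PCA in \cite{WEM}. The rows and columns are indexed by the $\ell$-subsets of $[N]$. For $1\leq r\leq\ell$, set $X_{S,T}=g_{S\triangle T}$ if $|S\triangle T|=2r$, and $X_{S,T}=0$ otherwise. Then $\sigma^{2}=\binom{\ell}{r}\binom{N-\ell}{r}$.

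\begin{corollary}
If $\ell\leq N/10$, then $\E\|X\|\lesssim\sqrt{\ell/r}\;\sigma(X)$.
\end{corollary}
\begin{proof}
For unit vectors $w,u$ and an $r$-set $I$, put $\alpha_{I}=\sum_{S\supset I}|w_{S}|^{2}$ and $\beta_{I}=\sum_{S\supset I}|u_{S}|^{2}$. Both families sum to $\binom{\ell}{r}$. By Cauchy--Schwarz, the coefficient $A_{K}$ of $g_{K}$ satisfies $|\langle w,A_{K}u\rangle|\leq\sum\sqrt{\alpha_{I}\beta_{K\setminus I}}$, the sum being over the $r$-subsets $I$ of $K$. Hence $\sigma_{*}^{2}\leq\binom{2r}{r}\binom{\ell}{r}^{2}$, and
\[\sigma^{2}/\sigma_{*}^{2}\geq\Big(\frac{N-\ell}{4\ell}\Big)^{r}\geq\Big(\frac{N}{5\ell}\Big)^{r}.\]
Since $\log(2d)\lesssim\ell\log(N/5\ell)$, Theorem \ref{main2}(1) gives the claim.
\end{proof}

The logarithm in \eqref{nck} was first removed for these matrices by Kothari and Xu \cite{KX}. The bound $\sqrt{\ell/r}$ is proved in \cite{Kikuchi} for $\ell\lesssim N/(r^{2}\log^{2}N)$.

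\subsection{Anticommuting generators}\label{sec:fermi}
Let $\gamma_{1},\ldots,\gamma_{2N}$ be anticommuting self-adjoint unitaries of size $d=2^{N}$, and let $X=\sum_{a<b}g_{ab}\,\mathrm{i}\gamma_{a}\gamma_{b}$. Suppose that a real antisymmetric matrix $x$ has eigenvalues $\pm\mathrm{i}\lambda_{1},\ldots,\pm\mathrm{i}\lambda_{N}$, with $\lambda_{j}\geq0$. Bringing $x$ to block diagonal form shows that $\|\sum_{a<b}x_{ab}\,\mathrm{i}\gamma_{a}\gamma_{b}\|=\sum_{j}\lambda_{j}$. It follows that
\[\sigma\sim N,\qquad\sigma_{*}\sim\sqrt{N},\qquad\E\|X\|\sim N^{3/2}\sim\sigma\sqrt{\log d}.\]
As $\sigma/\sigma_{*}\to\infty$, Theorem \ref{main2} would be false with $\sigma_{*}$ in place of $\ts$.

\subsection{Sums of independent matrices}
\begin{corollary}
Let $Z=\sum_{i}Z_{i}$, where the $Z_{i}$ are independent, centered, self-adjoint $d\times d$ matrices with $\|Z_{i}\|\leq R$. Define $\sigma(Z)$ and $\sigma_{*}(Z)$ from the covariance of $Z$. Then, for $0<\epsilon\leq1$,
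\[\E\|Z\|\lesssim\epsilon^{-1}\sigma(Z)+d^{\epsilon}\sigma_{*}(Z)+R(\log d)^{2}.\]
\end{corollary}
\begin{proof}
Let $X$ be the Gaussian matrix with the covariance of $Z$. Brailovskaya and van Handel \cite{BrvH} prove that
\[\big|\E\|Z\|-\E\|X\|\big|\lesssim\sigma_{*}\sqrt{\log d}+R^{\frac13}\sigma^{\frac23}(\log d)^{\frac23}+R\log d.\]
The middle term is at most $\sigma+R(\log d)^{2}$, and $\sqrt{\log d}\leq\max(\epsilon^{-1},d^{\epsilon})$. Now apply Theorem \ref{main1}.
\end{proof}

\section{Proof of the main theorem}
\subsection{A multiplicative norm}
For a finite-dimensional complex Hilbert space $H$, let $\mathcal{L}(H)$ be the space of operators on $H$, with inner product $\langle P,P'\rangle=\Tr(P^{*}P')$. For a positive semidefinite operator $M$ on $H_{1}\otimes\cdots\otimes H_{s}$, define
\[\eta(M)=\max\big\{|\Tr[M(P_{1}\otimes\cdots\otimes P_{s})]|:\ P_{j}\in\mathcal{L}(H_{j}),\ \|P_{j}\|_{F}\leq1\big\}.\]
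If $M_{i}$ acts on $\bigotimes_{j=1}^{s}H_{ij}$ for $i\in[q]$, we regard $M_{1}\otimes\cdots\otimes M_{q}$ as acting on the product of the $s$ spaces $\bigotimes_{i=1}^{q}H_{ij}$.

\begin{lemma}\label{mult}
If $M_{1},\ldots,M_{q}$ are positive semidefinite, then
\[\eta(M_{1}\otimes\cdots\otimes M_{q})\leq\eta(M_{1})\cdots\eta(M_{q}).\]
\end{lemma}

We show that a high tensor power has a symmetric maximizer, in the spirit of Banach's theorem on symmetric forms \cite{Banach}. We then use the postselection technique of \cite{CKR}.

\begin{proof}
We use the following inequality for $M\succeq0$ and an arbitrary operator $Z$:
\begin{equation}\label{cs}
|\Tr(MZ)|^{2}\leq\Tr(M|Z|)\Tr(M|Z^{*}|).
\end{equation}
To see it, write $Z=U|Z|$ with $U$ unitary, and apply Cauchy--Schwarz to $|Z|^{1/2}U^{*}M^{1/2}$ and $|Z|^{1/2}M^{1/2}$. If $M\succ0$, equality forces $U|Z|^{1/2}$ to be proportional to $|Z|^{1/2}$, so $Z$ is a scalar multiple of $|Z|$.

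Fix $N\geq2$. Let $E_{j}=\bigotimes_{i=1}^{q}\mathcal{L}(H_{ij})^{\otimes N}$, and call its tensor factors \emph{slots}; there are $N$ slots of each type $i$. On $E_{1}\times\cdots\times E_{s}$ consider the multilinear form
\[F(P_{1},\ldots,P_{s})=\Tr\Big[\Big(\bigotimes_{i}M_{i}^{\otimes N}\Big)\Big(\bigotimes_{j}P_{j}\Big)\Big].\]
Let $\|F\|$ be the maximum of $|F|$ over tuples of unit vectors. Taking tensor powers of a maximizer for $\eta$ shows that
\begin{equation}\label{super}
\eta(M_{1}\otimes\cdots\otimes M_{q})^{N}\leq\|F\|.
\end{equation}
We may assume $\|F\|>0$.

\smallskip
\emph{Step 1: folds.} Choose two different slots of the same type $i$. Write an elementary tensor in $E_{j}$ as $P\otimes P'\otimes R$, where $P,P'$ occupy these slots and $R$ occupies all the others. Define
\[\Theta(P\otimes P'\otimes R)=|P\rangle\langle P'^{*}|\otimes R,\]
where $|P\rangle\langle P'^{*}|$ is the operator $Y\mapsto\Tr(P'Y)P$ on the Hilbert space $\mathcal{L}(H_{ij})$. Then $\Theta$ extends to a linear isometry from $E_{j}$ onto $\mathcal{L}(K_{j})$. Here $K_{j}$ is the tensor product of $\mathcal{L}(H_{ij})$ with the spaces on which $R$ acts. If $\tau$ exchanges the two slots, then
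\begin{equation}\label{swap}
\Theta(P_{j})^{*}=\Theta(\tau P_{j}^{*})\qquad(P_{j}\in E_{j}).
\end{equation}
Since $M_{i}$ is self-adjoint, checking on elementary tensors gives
\begin{equation}\label{fold}
F(P_{1},\ldots,P_{s})=\Tr\Big[M^{\Theta}\bigotimes_{j}\Theta(P_{j})\Big],\qquad M^{\Theta}=|M_{i}\rangle\langle M_{i}|\otimes M_{\rm rest}\succeq0,
\end{equation}
where $M_{\rm rest}$ is the product of the factors in the other slots. We call these maps $\Theta$, together with the identity map, \emph{folds}. For the identity, \eqref{fold} holds with $M^{\Theta}=\bigotimes_{i}M_{i}^{\otimes N}$.

Given a fold and a tuple $(P_{j})$ of unit vectors, put
\[P_{j}^{+}=\Theta^{-1}\big(|\Theta(P_{j})|\big),\qquad P_{j}^{-}=\Theta^{-1}\big(|\Theta(P_{j})^{*}|\big).\]
These are unit vectors too. The absolute value respects tensor products, so \eqref{cs} and \eqref{fold} give $|F(P)|^{2}\leq F(P^{+})F(P^{-})$. Hence, if $P$ maximizes $|F|$, so do $P^{+}$ and $P^{-}$.

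\smallskip
\emph{Step 2: a symmetric maximizer.} Let $G_{ij}$ be independent random operators, each uniform on a finite set of positive definite operators that spans $\mathcal{L}(H_{ij})$. Define a linear functional on $E_{j}$ by
\[\omega_{j}(P_{j})=\E\Tr\Big[\Big(\bigotimes_{i}G_{ij}^{\otimes N}\Big)P_{j}\Big].\]
For every fold, $\omega_{j}(P_{j})=\Tr[\Omega_{j}^{\Theta}\,\Theta(P_{j})]$ with $\Omega_{j}^{\Theta}$ positive \emph{definite}. This is clear for the identity. For the other folds,
\[\Omega_{j}^{\Theta}=\E\big[|G_{ij}\rangle\langle G_{ij}|\otimes G_{\rm rest}\big],\]
where $G_{\rm rest}\succeq cI$ for some deterministic $c>0$, and $\E|G_{ij}\rangle\langle G_{ij}|\succ0$ by the spanning assumption.

Among the maximizers of $|F|$, a compact set, choose one that maximizes $\prod_{j}|\omega_{j}(P_{j})|$. This product is positive, since Step 1 with the identity fold provides a maximizer with all $P_{j}\succeq0$. After multiplying by phases, we may assume that $\omega_{j}(P_{j})>0$ for all $j$.

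Fix a fold. By \eqref{cs}, $\omega_{j}(P_{j})^{2}\leq\omega_{j}(P_{j}^{+})\,\omega_{j}(P_{j}^{-})$ for each $j$. Both $P^{+}$ and $P^{-}$ are maximizers of $|F|$, so by the choice of $P$ all these inequalities are equalities. Thus $\Theta(P_{j})$ is a multiple of a positive semidefinite operator. As $\omega_{j}(P_{j})>0$, it is itself positive semidefinite.

The identity fold now gives $P_{j}^{*}=P_{j}$, and then \eqref{swap} gives $\tau P_{j}=P_{j}$ for every exchange $\tau$ of two slots of the same type. So
\[P_{j}\in\bigotimes_{i}\mathrm{Sym}^{N}\big(\mathcal{L}(H_{ij})\big).\]

\smallskip
\emph{Step 3: conclusion.} By Schur's lemma, the orthogonal projection onto $\mathrm{Sym}^{N}(\C^{D})$ equals $\binom{N+D-1}{N}\int|\xi^{\otimes N}\rangle\langle\xi^{\otimes N}|\,d\xi$, with $d\xi$ the uniform probability measure on the unit sphere. Therefore each $P_{j}$ is an integral of tensors $\bigotimes_{i}\xi_{ij}^{\otimes N}$, with $\|\xi_{ij}\|_{F}=1$, against a complex measure whose total variation is at most a polynomial in $N$. On such tensors,
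\[|F|=\prod_{i}\Big|\Tr\Big[M_{i}\bigotimes_{j}\xi_{ij}\Big]\Big|^{N}\leq\prod_{i}\eta(M_{i})^{N}.\]
Hence $\|F\|\leq\mathrm{poly}(N)\prod_{i}\eta(M_{i})^{N}$. Combine this with \eqref{super}, take $N$th roots, and let $N\to\infty$.
\end{proof}

\subsection{Estimates for a single pairing}
In the rest of this section the $A_{a}$ are self-adjoint, $X\neq0$, and
\[\mu=(\E\|X\|^{2})^{\frac12},\qquad\text{so that}\quad\sigma_{*}\leq\sigma\leq\mu.\]

\begin{lemma}\label{word}
Let $u,w$ be unit vectors, $B_{0},\ldots,B_{m}\in M_{d}(\C)$ and $\beta=\prod_{l}\|B_{l}\|$. Define $T\in(\C^{n})^{\otimes m}$ by
\[T_{a_{1}\ldots a_{m}}=\langle w,B_{0}A_{a_{1}}B_{1}\cdots A_{a_{m}}B_{m}u\rangle.\]
Then $\|T\|_{2}^{2}\leq\sigma^{2m}\beta^{2}$ and $\eta(TT^{*})\leq(\sigma\sigma_{*})^{m}\beta^{2}$, where $\eta$ refers to the $m$ factors $\C^{n}$.
\end{lemma}
\begin{proof}
For $P\in M_{n}(\C)$ let $\Phi_{P}(Z)=\sum_{a,b}P_{ba}A_{a}ZA_{b}$, and let $\Gamma_{l}(Z)=B_{l}ZB_{l}^{*}$. Then
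\[\Tr[TT^{*}(P_{1}\otimes\cdots\otimes P_{m})]=\big\langle w,(\Gamma_{0}\Phi_{P_{1}}\Gamma_{1}\cdots\Phi_{P_{m}}\Gamma_{m})(uu^{*})\,w\big\rangle.\]
For $Z\succeq0$ we have $0\preceq\Phi_{I}(Z)\preceq\sigma^{2}\|Z\|I$. This gives the first bound.

For the second bound, it suffices to show that
\[\|\Phi_{P}(Z)\|_{F}\leq\sigma\sigma_{*}\|P\|_{F}\|Z\|_{F}.\]
Write $A(x)=\sum_{a}x_{a}A_{a}$. A singular value decomposition of $P$ gives $\Phi_{P}(Z)=\sum_{c}\lambda_{c}A(x_{c})ZA(y_{c})$, with orthonormal bases $(x_{c}),(y_{c})$ of $\C^{n}$ and $\sum_{c}\lambda_{c}^{2}=\|P\|_{F}^{2}$. We have $\|A(x_{c})\|\leq\sigma_{*}$ and $\sum_{c}A(y_{c})A(y_{c})^{*}=\sum_{a}A_{a}^{2}$. Hence
\[\|\Phi_{P}(Z)\|_{F}\leq\sigma_{*}\|P\|_{F}\Big(\sum_{c}\|ZA(y_{c})\|_{F}^{2}\Big)^{\frac12}\leq\sigma_{*}\sigma\|P\|_{F}\|Z\|_{F}.\qedhere\]
\end{proof}

For a partition $\pi$ of $[2k]$ into pairs, let
\[\val(\pi)=\sum_{f}\Tr(A_{f(1)}\cdots A_{f(2k)}),\]
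where $f:[2k]\to[n]$ ranges over the functions that are constant on each pair. Wick's formula and Buchholz's inequality \cite{Buchholz} state that
\begin{equation}\label{wick}
\E\Tr X^{2k}=\sum_{\pi}\val(\pi),\qquad|\val(\pi)|\leq\Tr\Big(\sum_{a}A_{a}^{2}\Big)^{k}\leq d\,\sigma^{2k}.
\end{equation}

\begin{lemma}\label{pairing}
Divide $[2k]$ into $J$ consecutive intervals. Form the simple graph on these intervals in which two distinct intervals are adjacent if some pair of $\pi$ meets both. If this graph has $t\geq1$ edges, then
\[|\val(\pi)|\leq d^{J}\mu^{2k}(\sigma_{*}/\mu)^{t/4}.\]
\end{lemma}
\begin{proof}
Split the intervals into two classes $\mathcal{I}$ and $\mathcal{J}$ so that $t'\geq t/2$ edges join the two classes. A random split does this on average. For each of these $t'$ edges, \emph{mark} exactly one pair of $\pi$ that realizes it.

For each unmarked pair $c$, let $X_{c}$ be an independent copy of $X$. Since $\E(X_{c}\otimes X_{c})=\sum_{a}A_{a}\otimes A_{a}$, we may put $X_{c}$ in both positions of $c$ and take the expectation. Only the labels of the marked pairs are then summed.

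Condition on the $X_{c}$. Expand the trace in the standard basis, and insert $I=\sum_{l}e_{l}e_{l}^{*}$ between consecutive intervals. This produces $d^{J}$ terms. In each term, interval $i$ contributes a tensor $T_{i}$ as in Lemma \ref{word}, with one index for each marked position in the interval. The corresponding constants $\beta_{i}$ satisfy $\prod_{i}\beta_{i}\leq\prod_{c}\|X_{c}\|^{2}$. The term itself is the contraction $S$ of all these tensors along the marked pairs.

For $i\in\mathcal{I}$ and $j\in\mathcal{J}$, let $H_{ij}=\C^{n}$ if a marked pair joins $i$ to $j$, and let $H_{ij}=\C$ otherwise. There is at most one such pair. So $T_{i}\in\bigotimes_{j}H_{ij}$ has its indices in \emph{different} factors, and $T_{j}\in\bigotimes_{i}H_{ij}$. With $Y_{j}=\overline{T_{j}}$,
\[|S|^{2}=\Tr\Big[\Big(\bigotimes_{i\in\mathcal{I}}T_{i}T_{i}^{*}\Big)\Big(\bigotimes_{j\in\mathcal{J}}Y_{j}Y_{j}^{*}\Big)\Big].\]
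Since $\|Y_{j}Y_{j}^{*}\|_{F}=\|T_{j}\|_{2}^{2}$, Lemmas \ref{mult} and \ref{word} give
\[|S|^{2}\leq\prod_{i\in\mathcal{I}}\eta(T_{i}T_{i}^{*})\prod_{j\in\mathcal{J}}\|T_{j}\|_{2}^{2}\leq(\sigma\sigma_{*})^{t'}\sigma^{2t'}\prod_{c}\|X_{c}\|^{4}.\]
Take square roots, sum the $d^{J}$ terms, and average over the $k-t'$ independent matrices $X_{c}$. We obtain
\[|\val(\pi)|\leq d^{J}(\sigma^{3}\sigma_{*})^{t'/2}\mu^{2(k-t')}\leq d^{J}\mu^{2k}(\sigma_{*}/\mu)^{t'/2}.\qedhere\]
\end{proof}

\subsection{Counting pairings}
Let $2k$ be a power of two, and let $1\leq p\leq k$. Let $b$ be the power of two with $p\leq b<2p$, and put $J_{0}=2k/b$. For $J=1,2,4,\ldots,J_{0}$, divide $[2k]$ into $J$ intervals of equal length. Let $t_{J}(\pi)$ be the number of edges of the graph in Lemma \ref{pairing}. Define
\[t(\pi)=\max\{t_{J}(\pi):\ t_{J}(\pi)>8pJ\},\]
with $t(\pi)=0$ if no $J$ qualifies.

\begin{lemma}\label{count}
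For every integer $t\geq0$, at most $(C_{0}p)^{2k}(2k)^{4t}$ pairings have $t(\pi)=t$, where $C_{0}=2^{38}$.
\end{lemma}
\begin{proof}
Let $\mathcal{G}_{J}$ be the edge set of the graph at scale $J$, together with a loop at each interval that contains a pair of $\pi$. If $t(\pi)=t$, then
\[|\mathcal{G}_{J}|\leq t_{J}(\pi)+J\leq9pJ+t\qquad\text{for every }J.\]
The set $\mathcal{G}_{1}$ is a single loop. When the intervals are halved, each edge or loop has at most four possible refinements. So $\mathcal{G}_{J}$ leaves at most $16^{|\mathcal{G}_{J}|}$ possibilities for $\mathcal{G}_{2J}$. As $pJ_{0}\leq2k$, the number of possibilities for $\mathcal{G}_{J_{0}}$ is at most
\[16^{9pJ_{0}+t\log_{2}J_{0}}\leq16^{18k}(2k)^{4t}.\]

Next record how many pairs of $\pi$ realize each element of $\mathcal{G}_{J_{0}}$. These are positive integers with sum $k$, so there are at most $2^{k}$ choices. Two pairings with the same record differ by a permutation that preserves every interval. There are $(b!)^{J_{0}}\leq(2p)^{2k}$ such permutations. The product of the three counts is at most $(C_{0}p)^{2k}(2k)^{4t}$.
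\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Replace each $A_{a}$ by $\left[\begin{smallmatrix}0&A_{a}\\A_{a}^{*}&0\end{smallmatrix}\right]$. This doubles $d$ and preserves $\|X\|$, $\sigma$ and $\sigma_{*}$. So we may assume that the $A_{a}$ are self-adjoint, and also that $X\neq0$.

Put $p=1/\epsilon$ and $L=\log d$. Let $p_{0}$ be a large universal constant. The statement for $p=p_{0}$ implies it for $1\leq p\leq p_{0}$, and for $p>\sqrt{L}$ it follows from \eqref{nck}. If $\mu\leq d^{1/p}\sigma_{*}$, there is nothing to prove. We therefore assume that
\[p_{0}\leq p\leq\sqrt{L},\qquad\sigma_{*}/\mu\leq d^{-1/p}.\]
Let $2k$ be the power of two in $[L,2L)$, so that $p\leq k$. For $p_{0}$ large enough,
\begin{equation}\label{large}
d^{1/(16p)}\geq e^{\sqrt{L}/16}\geq2(2k)^{4},\qquad(C_{0}p)^{2k}\leq d^{2\log(C_{0}p)}\leq d^{p}.
\end{equation}

By \eqref{wick} and Lemma \ref{count}, the pairings with $t(\pi)=0$ contribute at most $d(C_{0}p\sigma)^{2k}$ to $\E\Tr X^{2k}$.

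Suppose next that $t(\pi)=t>0$, and let $J$ be a scale at which this value is attained. Then $J<t/(8p)$, so Lemma \ref{pairing} gives
\[|\val(\pi)|\leq d^{t/(8p)}d^{-t/(4p)}\mu^{2k}=d^{-t/(8p)}\mu^{2k}.\]
Also $8pJ<t\leq J^{2}/2$, whence $J>16p$ and $t>128p^{2}$. By Lemma \ref{count} and \eqref{large}, the total contribution of these pairings is at most
\[\mu^{2k}d^{p}\sum_{t>128p^{2}}(2k)^{4t}d^{-t/(8p)}\leq\mu^{2k}d^{p}\sum_{t>128p^{2}}2^{-t}d^{-t/(16p)}\leq d^{-7p}\mu^{2k}.\]
Consequently
\[\mu^{2k}\leq\E\Tr X^{2k}\leq d(C_{0}p\sigma)^{2k}+\tfrac12\mu^{2k}.\]
Since $2k\geq\log d$, we conclude that $\E\|X\|\leq\mu\leq(2d)^{1/(2k)}C_{0}p\sigma\lesssim p\sigma$.\qed

\section{The sharp inequality}
We now prove Theorem \ref{main2}. As in \cite{Fock}, we bound the creation part of multiplication by $X$ on polynomials of low degree. The bound comes from conditioning on some of the indices and applying the entropy chain rule, a device familiar from quantum de Finetti theorems \cite{BH}.

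A \emph{state} is a positive semidefinite matrix of trace one. We write
\[S(\rho)=-\Tr\rho\log\rho,\qquad D(\rho\|\gamma)=\Tr\rho(\log\rho-\log\gamma).\]
The first lemma is a variant of the substate theorem \cite{JRS}. Its proof uses the distributions of Nussbaum and Szko{\l}a \cite{NS}.

\begin{lemma}\label{substate}
Let $\rho,\gamma$ be states with $\operatorname{ran}\rho\subset\operatorname{ran}\gamma$, and let $\theta,\delta>0$. Then $\rho^{1/2}=\gamma^{1/2}B+E$, where
\[\|B\|\leq\tfrac12\sqrt{e^{\theta+1}/\delta},\qquad\|E\|_{F}^{2}\leq D(\rho\|\gamma)/\theta+\delta^{2}.\]
\end{lemma}
\begin{proof}
Put $t=\delta e^{-\theta-1}$ and $B=\int_{0}^{\infty}\gamma^{1/2}e^{-s\gamma}\rho^{1/2}e^{-st\rho}\,ds$. By Cauchy--Schwarz,
\[\|B\|^{2}\leq\Big\|\int_{0}^{\infty}\gamma e^{-2s\gamma}ds\Big\|\,\Big\|\int_{0}^{\infty}\rho e^{-2st\rho}ds\Big\|=\frac{1}{4t}.\]
Let $\gamma_{i},\rho_{j}$ be the positive eigenvalues of $\gamma,\rho$, with orthonormal eigenvectors $x_{i},y_{j}$. Let $\xi$ be a random variable equal to $\rho_{j}/\gamma_{i}$ with probability $\rho_{j}|\langle x_{i},y_{j}\rangle|^{2}$. Computing the entries $\langle x_{i},Ey_{j}\rangle$ of $E=\rho^{1/2}-\gamma^{1/2}B$ gives
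\[\|E\|_{F}^{2}=\E\Big(\frac{t\xi}{1+t\xi}\Big)^{2}\leq\mathbb{P}(\xi\geq e^{\theta+1})+\delta^{2}.\]
We have $\E\log\xi=D(\rho\|\gamma)$ and $\E\xi^{-1}\leq1$. So the nonnegative variable $\log\xi-1+\xi^{-1}$ has mean at most $D(\rho\|\gamma)$. It is at least $\theta$ when $\xi\geq e^{\theta+1}$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{moment}
Let the $A_{a}$ be self-adjoint, and suppose that $\ts\leq\sigma/\sqrt{Q}$. Then for every integer $m\geq1$ and every $\theta>0$,
\[(\E\Tr X^{2m})^{\frac1{2m}}\leq2d^{\frac1{2m}}\sigma\Big(\sqrt{\frac{\log d}{\theta}}+2\sqrt{m}\,(e^{\theta}/Q)^{\frac13}\Big).\]
\end{proposition}
\begin{proof}
Identify the $j$th $\C^{d}$-valued Wiener chaos with the symmetric functions $[n]^{j}\to\C^{d}$, under the $\ell_{2}$ norm. Multiplication by $X$ is then $\mathcal{U}+\mathcal{U}^{*}$, where $\mathcal{U}$ raises the degree by one. For $\psi$ of degree $j-1$ and $\phi$ of degree $j$,
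\[\langle\phi,\mathcal{U}\psi\rangle=\sqrt{j}\sum_{a\in[n]}\sum_{y\in[n]^{j-1}}\langle\phi(a,y),A_{a}\psi(y)\rangle.\]
Let $\beta$ be the supremum of $|\langle\phi,\mathcal{U}\psi\rangle|$ over such unit vectors and over $j\leq m$. Then
\[\E\Tr X^{2m}=\sum_{i=1}^{d}\|(\mathcal{U}+\mathcal{U}^{*})^{m}e_{i}\|^{2}\leq d(2\beta)^{2m}.\]
It remains to bound $\beta$, so fix $j\leq m$ and unit vectors $\phi,\psi$.

For $z\in[n]^{l}$, let $\Phi_{z}$ and $\Psi_{z}$ be the matrices whose columns are the vectors $\phi(z,y)$ and $\psi(z,y)$, as $y$ varies. Write $\Phi_{z}\Phi_{z}^{*}=p_{z}\rho_{z}$ with $\rho_{z}$ a state; indices with $p_{z}=0$ are omitted below. For each $l$ the weights $p_{z}$ sum to one, and $p_{z}\rho_{z}=\sum_{a}p_{za}\rho_{za}$.

The numbers $h_{l}=\sum_{z\in[n]^{l}}p_{z}S(\rho_{z})$, for $0\leq l\leq j$, lie in $[0,\log d]$. Hence some $l<j$ satisfies
\begin{equation}\label{chain}
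\sum_{z\in[n]^{l}}\sum_{a}p_{za}D(\rho_{za}\|\rho_{z})=h_{l}-h_{l+1}\leq\frac{\log d}{j}.
\end{equation}
By the symmetry of $\phi$,
\[\langle\phi,\mathcal{U}\psi\rangle=\sqrt{j}\sum_{z\in[n]^{l}}\sum_{a}\Tr(\Phi_{za}^{*}A_{a}\Psi_{z}).\]
Put $\delta=(e^{\theta}/Q)^{1/3}$. The polar decomposition and Lemma \ref{substate} give
\[\Phi_{za}=\sqrt{p_{za}}\,\big(\rho_{z}^{1/2}B_{za}+E_{za}\big)W_{za},\qquad\|W_{za}\|\leq1.\]
We have $\sum_{z,a}\|A_{a}\Psi_{z}\|_{F}^{2}\leq\sigma^{2}$. By Cauchy--Schwarz and \eqref{chain}, the terms with $E_{za}$ therefore contribute at most
\[\sqrt{j}\,\sigma\Big(\frac{\log d}{j\theta}+\delta^{2}\Big)^{\frac12}\leq\sigma\Big(\sqrt{\frac{\log d}{\theta}}+\sqrt{m}\,\delta\Big).\]
For the terms with $B_{za}$, the definition of $\ts$ gives
\[\sum_{z}\sum_{a}\sqrt{p_{za}}\,\|\rho_{z}^{1/2}A_{a}\Psi_{z}\|_{1}\leq\ts\sum_{z}\sqrt{p_{z}}\,\|\Psi_{z}\|_{F}\leq\ts.\]
So these terms contribute at most $\frac12\sqrt{me^{\theta+1}/\delta}\;\ts\leq\sqrt{m}\,\delta\sigma$. Adding the two contributions gives the required bound on $\beta$.
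\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Passing to the self-adjoint dilation doubles $d$ and preserves $\sigma$. It does not increase $\ts$. Indeed, split $U$ and $V$ into two blocks each. Then
\[\|U_{1}A_{a}V_{2}+U_{2}A_{a}^{*}V_{1}\|_{1}\leq\|U_{1}A_{a}V_{2}\|_{1}+\|V_{1}^{*}A_{a}U_{2}^{*}\|_{1},\]
and $\|U_{1}\|_{F}\|V_{2}\|_{F}+\|V_{1}\|_{F}\|U_{2}\|_{F}\leq\|U\|_{F}\|V\|_{F}$.

For bounded $\Lambda$ the inequality follows from \eqref{nck}. For large $\Lambda$, apply Proposition \ref{moment} to the dilation with
\[Q=e^{\Lambda-1},\qquad\theta=\Lambda-1-6\log\Lambda,\qquad m=\lceil\Lambda\log(2d)\rceil.\]
Then $(e^{\theta}/Q)^{1/3}=\Lambda^{-2}$ and $m\leq4\Lambda\log(2d)$, so
\[\E\|X\|\leq2e^{1/(2\Lambda)}\Big(\sqrt{\frac{\Lambda}{\theta}}+\frac{4}{\Lambda}\Big)\,\sigma\sqrt{\frac{\log(2d)}{\Lambda}}.\]
This gives the stated inequality.

It remains to compare the parameters. Taking $U=w^{*}$ and $V=u$ shows that $\sigma_{*}\leq\ts$. The bound $\|UA_{a}V\|_{1}\leq\|U\|_{F}\|A_{a}V\|_{F}$ shows that $\ts\leq\sigma$. Now let $\|U\|_{F}=\|V\|_{F}=1$.

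(1) The vectors with entries $w_{i}=\|Ue_{i}\|_{2}$ and $u_{j}=\|V^{*}e_{j}\|_{2}$ have norm one. Expanding $A_{a}$ in matrix units gives $\|UA_{a}V\|_{1}\leq\langle w,A_{a}u\rangle$.

(2) We have
\[\|UA_{a}V\|_{1}^{2}\leq\|UA_{a}^{1/2}\|_{F}^{2}\|A_{a}^{1/2}V\|_{F}^{2}=\Tr(U^{*}UA_{a})\Tr(VV^{*}A_{a}).\]
By convexity, $\sum_{a}(\Tr\rho A_{a})^{2}\leq\sigma_{*}^{2}$ for every state $\rho$. Now sum over $a$ and apply Cauchy--Schwarz.

(3) Here $\|UA_{a}V\|_{1}=\|UA_{a}V\|_{F}$, and
\[\sum_{a}\|UA_{a}V\|_{F}^{2}=\sum_{i,j}\sum_{a}|\langle U^{*}e_{i},A_{a}Ve_{j}\rangle|^{2}\leq\sigma_{*}^{2}.\]

In all three cases $\ts\leq\sigma_{*}$.
\end{proof}

\end{document}
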